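\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
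\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}

\title{\textsc{\Large The integral Hodge and Tate conjectures for abelian varieties in transcendence degree one}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
To every complex elliptic curve with transcendental $j$-invariant we attach an explicit abelian variety, isogenous to a product of elliptic curves, on which the integral Hodge conjecture for one-cycles fails. It is defined over a field of transcendence degree one over $\QQ$. The proof goes by good reduction modulo $2$ and uses a new obstruction, in coherent cohomology, to being a direct factor of a product of Jacobians. The same obstruction shows that the $p$-adic integral Tate conjecture for one-cycles fails for supersingular abelian varieties in every characteristic $p$, and already for an abelian variety defined over the global field $\FF_8(t)$.
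\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field, and let $\ca P_A$ be the Poincar\'e bundle on $A\times\wh A$. The curve class
\[
\rho_A=c_1(\ca P_A)^{2g-1}/(2g-1)!
\]
is integral in Betti, $\ell$-adic and crystalline cohomology. Over $\CC$, Beckmann and de Gaay Fortman showed that $\rho_A$ is algebraic exactly when $A\times \wh A$ satisfies the integral Hodge conjecture for one-cycles. If $A$ has a principal polarization $\theta$, this is also equivalent to the algebraicity of the minimal class $\gamma_\theta=\theta^{g-1}/(g-1)!$, see \cite[Theorem 1.1]{BGF}. Voisin added a geometric interpretation: $\rho_A$ is algebraic exactly when $A$ is a direct factor of a product of Jacobians \cite{Voi}.

Engel, de Gaay Fortman and Schreieder then proved that these conditions can fail \cite{EGFS}. Their obstruction comes from the combinatorics of a toric degeneration. It applies to the very general member of a family with at least nine parameters. This leaves open how special a counterexample can be, and in particular over which fields one exists. Our main result is that a single transcendental number suffices.

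\begin{theorem}\label{th:main}
Let $E$ be any complex elliptic curve with transcendental $j$-invariant, and let $E_1$ be the complex elliptic curve with $j$-invariant $32000/23$. Choose bases $(P,Q)$ of $E[2]$ and $(P_1,Q_1)$ of $E_1[2]$. Let $A$ be the quotient of $E_1^4\times E$ by the subgroup generated by
\[
(P_1,Q_1,0,0,0),\quad (0,0,P_1,Q_1,0),\quad (P_1,0,0,0,P),\quad (0,0,P_1,0,Q).
\]
Then the following assertions hold.
\begin{enumerate}
\item No odd multiple of $\rho_A$ is algebraic. In particular, the integral Hodge conjecture for one-cycles fails on $A\times\wh A$.
\item There is a principally polarized abelian variety isogenous to $E_1^8\times E^2$ on which no odd multiple of the minimal class is algebraic.
\end{enumerate}
\end{theorem}

Thus a counterexample can be defined over every algebraically closed subfield of $\CC$ other than $\overline\QQ$. We do not settle the case of $\overline\QQ$, see Question \ref{q:numberfields}.

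The method is not limited to the prime $2$. Engel and Schreieder showed that a prime $p$ divides every algebraic multiple of the minimal curve class on a very general principally polarized abelian variety of dimension at least $2p$ \cite{ES}. For the class $\rho_A$ and arbitrary polarizations, dimension $p+1$ is enough.

\begin{theorem}\label{th:allprimes}
Let $p$ be a prime and let $(g,d)$ be either $(2p,\,p-1)$ or $(p+1,\,p)$. There is a complex abelian variety $A$ of dimension $g$, defined over a field of transcendence degree at most $d$ over $\QQ$, such that $m\rho_A$ is algebraic only if $p$ divides $m$.
\end{theorem}

Both theorems are deduced from a phenomenon in characteristic $p$. Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p$. We call a class in $H^{2n-2}_{\mathrm{cris}}(X/W(k))^{\varphi=p^{n-1}}$ \emph{$p$-adically algebraic} if it is the class of an element of $\CH_1(X)\otimes\ZZ_p$. A class in this group which is a rational multiple of a cycle class, but is not $p$-adically algebraic, is a counterexample to the $p$-adic integral Tate conjecture for one-cycles.

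\begin{theorem}\label{th:tate}
Let $p$ and $(g,d)$ be as in Theorem \ref{th:allprimes}, and let $k$ be an algebraically closed field of transcendence degree at least $d$ over $\FF_p$. There is a supersingular abelian variety $A$ of dimension $g$ over $k$ with the following properties.
\begin{enumerate}
\item $A$ is not a direct factor of a product of Jacobians.
\item The class $\rho_A$ is not $p$-adically algebraic.
\item There is a principally polarized abelian variety isogenous to $A\times\wh A$ whose minimal class is not $p$-adically algebraic.
\end{enumerate}
For $p=2$ and $(g,d)=(4,1)$, one can take $A$ to be defined over the global field $\FF_8(t)$.
\end{theorem}

These abelian varieties are quotients of powers of a supersingular elliptic curve by infinitesimal subgroup schemes. In particular, $\ell$-adic cohomology with $\ell\neq p$ does not distinguish them from products of elliptic curves.

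Finally, principally polarized examples exist in dimension four, which is the smallest possible dimension.

\begin{theorem}\label{th:fourfold}
There is a supersingular principally polarized abelian fourfold in characteristic $2$ whose minimal class is not $2$-adically algebraic. There is also a principally polarized complex abelian fourfold, defined over a field of transcendence degree at most three over $\QQ$, on which no odd multiple of the minimal class is algebraic.
\end{theorem}

As a by-product, this gives a short and independent proof of the theorem of \cite{EGFS} on curves in very general principally polarized abelian varieties, see Remark \ref{rem:EGFS}.

\medskip
Let us describe the idea. Let $X\to Y$ be an abelian scheme over a projective variety in characteristic $p$, and let $V$ be the first higher direct image of $\OO_X$. Suppose that the geometric generic fibre is a direct factor of a product of Jacobians. After an alteration of $Y$ the curves extend to stable families. A family of curves has no higher direct images beyond the first, and this forces the natural map $H^i(Y,V)\to H^{i+1}(X,\OO_X)$ to have a retraction that commutes with Frobenius (Proposition \ref{prop:retraction}). On the other hand, when $X$ is an infinitesimal cover of a constant abelian scheme over a projective space, its coherent cohomology is easy to compute. We find examples without such a retraction, and alterations of the base cannot create one.

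The families that we use go back to Moret-Bailly \cite{MB}. Their higher-dimensional versions, including the family in Proposition \ref{prop:p+1}, were studied by R\"ossler and Schr\"oer in connection with non-liftability \cite{RS}. Petrov showed that the complex computing the relative coherent cohomology of an abelian scheme can fail to decompose in degree $p$ \cite{Pet}; our obstruction is a phenomenon of this kind. The study of $p$-primary properties of complex cycles by reduction modulo $p$ has a precedent in the work of Bloch and Esnault \cite{BE}. Reduction modulo primes was used by Hassett--Tschinkel and Totaro to shrink the field of definition of Koll\'ar's counterexamples \cite{Tot}.

\section{Notation}

\begin{itemize}
\item Varieties are integral. An \emph{alteration} is a proper, surjective and generically finite morphism of varieties. A \emph{Jacobian} is the Jacobian of a smooth projective connected curve. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$.

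\item In characteristic $p$, the letter $F$ denotes the absolute Frobenius morphism and the $p$-linear maps that it induces on the cohomology of structure sheaves. It also denotes the $p$-operation on Lie algebras. For an abelian variety $B$, the two meanings agree on $H^1(B,\OO_B)=\Lie\wh B$, see \cite[\S15, Theorem 3]{Mum}.

\item For an abelian scheme $\pi\colon X\to Y$, put $V=R^1\pi_*\OO_X=\Lie \wh X$. One has $R^\bullet\pi_*\OO_X=\bigwedge^\bullet V$, compatibly with base change \cite[2.5.2]{BBM}. The zero section gives a decomposition $R\pi_*\OO_X=\OO_Y\oplus\tau_{\geq1}R\pi_*\OO_X$, hence a morphism $\iota\colon V[-1]\to R\pi_*\OO_X$. For a line bundle $\ca L$ on $Y$ we obtain maps
\[
\iota\colon H^i(Y,V\otimes\ca L)\longrightarrow H^{i+1}(X,\pi^*\ca L).
\]
They are compatible with base change, with maps of line bundles, and with pullback along homomorphisms of abelian schemes.
\end{itemize}

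\section{Direct factors of products of Jacobians}

In this section we replace the algebraicity of $\rho_A$ by a condition on homomorphisms, which makes sense in any characteristic and specializes well. We then derive from it a constraint on coherent cohomology.

\subsection{The Jacobian exponent and one-cycles}

\begin{definition}
Let $A$ be an abelian variety over an algebraically closed field. Let $I(A)\subset\End(A)$ be the ideal of endomorphisms that factor through a product of Jacobians. The \emph{Jacobian exponent} $n(A)$ is the positive generator of $I(A)\cap\ZZ$. Over an arbitrary field, we define $n(A)$ by passing to an algebraic closure.
\end{definition}

The ideal $I(A)\cap \ZZ$ is non-zero, because $A$ is an isogeny factor of a Jacobian. We have $n(A)=1$ if and only if $A$ is a direct factor of a product of Jacobians. Moreover, $n(A)=n(\wh A)$, and $n(A)$ divides $n(A\times B)$ for any $B$. By spreading out, $n(A)$ is invariant under field extensions.

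The next lemma is a numerical form of an argument of Voisin \cite{Voi}; see also \cite{SS}. In it, $\rho_A$ and $\gamma_\theta$ are regarded as rational one-cycles modulo numerical equivalence.

\begin{lemma}\label{lem:cycles}
Let $A$ be an abelian variety over an algebraically closed field and let $m\in\ZZ$. Let $\Lambda$ be $\ZZ$ or $\ZZ_\ell$, where the prime $\ell$ may equal the characteristic. Assume one of the following.
\begin{enumerate}
\item Some $Z\in\CH_1(A\times\wh A)\otimes\Lambda$ has the same intersection numbers with divisors as $m\rho_A$.
\item $A$ is principally polarized by $\theta$, and some element of $\CH_1(A)\otimes\Lambda$ has the same intersection numbers with divisors as $m\gamma_\theta$.
\end{enumerate}
Then $m\in n(A)\Lambda$.
\end{lemma}

\begin{proof}
Assume 1. To a smooth projective curve $C$ with a morphism $(f,h)\colon C\to A\times\wh A$ we attach the endomorphism
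\[
\delta(C)\colon A=\Pic^0(\wh A)\xrightarrow{h^*}\Pic^0(C)=\Alb(C)\xrightarrow{f_*}A .
\]
It lies in $I(A)$. Normalizing the components of a cycle that represents $Z$ and extending linearly, we obtain $\delta(Z)\in I(A)\otimes\Lambda$. For $\phi\in\End(A)$, put $D_\phi=(\phi\times\id)^*c_1(\ca P_A)$. We claim that
\begin{equation}\label{eq:trace}
\deg\,(f,h)^*D_\phi=\pm\tr(\phi\circ\delta(C)),\qquad D_\phi\cdot\rho_A=\pm\tr(\phi),
\end{equation}
with signs independent of $C$ and $\phi$. We compute in \'etale cohomology at an auxiliary prime. For a basis $(e_i)$ of $H^1(A)$ with dual basis $(e_i^\vee)$ of $H^1(\wh A)$, we have $c_1(\ca P_A)=\pm\sum_i\omega_i$, where $\omega_i=e_i\otimes e_i^\vee$. The first degree in \eqref{eq:trace} is $\pm\sum_i\int_Cf^*\phi^*e_i\cup h^*e_i^\vee$. This is the asserted trace, since the identification $\Pic^0(C)=\Alb(C)$ is given by Poincar\'e duality. The second formula follows from $\rho_A=\pm\sum_i\prod_{j\neq i}\omega_j$.

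The trace form on $\End(A)\otimes\QQ$ is non-degenerate, so \eqref{eq:trace} gives $\delta(Z)=\pm m$. Since $\ZZ/n(A)$ injects into $\End(A)/I(A)$ and $\Lambda$ is flat over $\ZZ$, we conclude that $m\in n(A)\Lambda$.

In case 2, identify $A$ with $\wh A$. By \cite[Lemma 3.5]{BGF} we have $\rho_A=\pm(j_{1*}+j_{2*}-\Delta_*)\gamma_\theta$, where $j_1,j_2,\Delta\colon A\to A\times A$ are the two axes and the diagonal. Hence 2 implies 1.
\end{proof}

To pass to principal polarizations we use a trick of Grabowski \cite{Gra}.

\begin{lemma}\label{lem:ppav}
Let $A$ be an abelian variety over an algebraically closed field, and let $p$ be a prime dividing $n(A)$. Then $p$ divides $n(A')$ for some principally polarized $A'$ isogenous to $A\times\wh A$.
\end{lemma}

\begin{proof}
Write $\ca P_A=L_1\otimes L_2^{-1}$ with $L_1,L_2$ ample. Each $L_i$ is the pullback of a principal polarization under an isogeny $A\times\wh A\to A_i$, see \cite[\S23, Corollary 1 to Theorem 4]{Mum}. So the homomorphism $\phi_{L_i}\colon A\times\wh A\to\wh A\times A$ factors through $A_i$, and $n(A_i)\phi_{L_i}$ factors through a product of Jacobians. Up to signs, $\phi_{L_1}-\phi_{L_2}=\phi_{\ca P_A}$ is the exchange of the two factors. Therefore $n(A)$ divides $n(A_1)n(A_2)$.
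\end{proof}

\subsection{Specialization and lifting}

\begin{lemma}\label{lem:spec}
Let $\ca A$ be an abelian scheme over a discrete valuation ring, with generic fibre $A$ and special fibre $A_0$. Then $n(A_0)$ divides $n(A)$.
\end{lemma}

\begin{proof}
Put $m=n(A)$. After a finite extension, $[m]_A$ factors through $\prod_jJ(C_j)$, where the curves $C_j$ have semistable models $\ca C_j$. The scheme $\Pic^0(\ca C_j)$ is the identity component of the N\'eron model of $J(C_j)$, so $[m]_{\ca A}$ factors through $\prod_j\Pic^0(\ca C_j)$. Geometrically, the special fibre of this product is an extension of a product of Jacobians by a torus. Any homomorphism from it to $A_0$ kills the torus. Hence $m\in I(A_0)$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $A_0$ be a polarized abelian variety over an algebraically closed field of transcendence degree $d$ over $\FF_p$. Then there is a complex abelian variety $A$ of the same dimension, with a polarization of the same degree, such that $A$ is defined over a field of transcendence degree at most $d$ over $\QQ$ and $n(A_0)$ divides $n(A)$.
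\end{lemma}

\begin{proof}
Choose a level structure of level $N\geq3$ prime to $p$. Then $A_0$ defines a point $x$ of a fine moduli scheme $\ca M$ of finite type over $\ZZ[1/N]$. Every polarized abelian variety in characteristic $p$ lifts to characteristic zero \cite{NO}, so $\OO_{\ca M,x}$ has a prime ideal not containing $p$. Let $\mathfrak q$ be maximal among those. Every non-zero prime of the noetherian local domain $R=\OO_{\ca M,x}/\mathfrak q$ contains $p$. So $R$ has only finitely many primes of height one, and $\dim R=1$. By the dimension formula, the transcendence degree of $\operatorname{Frac}R$ over $\QQ$ equals that of $\kappa(x)$ over $\FF_p$, which is at most $d$. By the Krull--Akizuki theorem, some discrete valuation ring of $\operatorname{Frac}R$ dominates $R$. Now apply Lemma \ref{lem:spec} to the universal family and embed $\operatorname{Frac}R$ in $\CC$.
\end{proof}

\subsection{An obstruction in coherent cohomology}

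Until the end of Section \ref{sec:families}, we let $k=\overline\FF_p$. The following proposition is the key to all our results.

\begin{proposition}\label{prop:retraction}
Let $X\to Y$ be an abelian scheme over a projective variety over $k$. Suppose that the Jacobian exponent of its generic fibre is prime to $p$. Then there is an alteration $Y'\to Y$ such that the base change $\pi\colon X'\to Y'$ and the bundle $V'=R^1\pi_*\OO_{X'}$ satisfy the following for all $i$.
\begin{enumerate}
\item For every line bundle $\ca L$ on $Y'$, the map $\iota\colon H^i(Y',V'\otimes\ca L)\to H^{i+1}(X',\pi^*\ca L)$ is injective.
\item If $\eta\in H^i(Y',V')$ and $\iota(\eta)\in F\big(H^{i+1}(X',\OO_{X'})\big)$, then $\eta\in F\big(H^i(Y',V')\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m$ be the Jacobian exponent. Over a finite extension $K$ of $k(Y)$, there are pointed curves $C_j$ of positive genus and homomorphisms
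\[
\beta_j\colon\wh X_K\to\Pic^0(C_j),\qquad \gamma_j\colon\Pic^0(C_j)\to\wh X_K,\qquad \textstyle\sum_j\gamma_j\beta_j=[m].
\]
After enlarging $K$, we find a normal alteration $Y'\to Y$ with function field $K$ over which the $C_j$ extend to stable pointed curves $q_j\colon\ca C_j\to Y'$, see \cite[2.24]{dJ}. The scheme $J_j=\Pic^0(\ca C_j/Y')$ is semi-abelian, with Lie algebra $R^1q_{j*}\OO_{\ca C_j}$, see \cite[8.4/1, 9.4/1]{BLR}. Over a normal base, a homomorphism between the generic fibres of two semi-abelian schemes extends \cite[I.2.7]{FC}. So we obtain $\beta_j\colon\wh{X'}\to J_j$ and $\gamma_j\colon J_j\to\wh{X'}$, and still $\sum_j\gamma_j\beta_j=[m]$.

The homomorphism $\beta_j$ corresponds to a line bundle on $\ca C_j\times_{Y'}\wh{X'}$ that is trivialized along the marked section and along the zero section. By biduality, this line bundle defines a morphism $f_j\colon\ca C_j\to X'$. It sends the marked section to zero and induces $\beta_j$ on $\Pic^0$. The fibres of $q_j$ have dimension one, so $R^aq_{j*}\OO_{\ca C_j}=0$ for $a\geq2$. Truncation therefore provides the middle arrow in
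\[
r_j\colon\ R\pi_*\OO_{X'}\xrightarrow{\ f_j^*\ }Rq_{j*}\OO_{\ca C_j}\longrightarrow R^1q_{j*}\OO_{\ca C_j}[-1]\xrightarrow{\ \Lie\gamma_j\ }V'[-1].
\]
Put $r=m^{-1}\sum_jr_j$. The endomorphism $r\circ\iota$ of $V'[-1]$ is determined by its effect on the only cohomology sheaf, where it is $m^{-1}\sum_j\Lie(\gamma_j\beta_j)=\id$. Thus $r\circ\iota=\id$. Tensoring with $\ca L$ and taking cohomology proves 1.

The first two arrows in $r_j$ commute with Frobenius by functoriality. The third comes from a map of vector bundles. It commutes with $F$ at the generic point, where it is the differential of a homomorphism of abelian varieties, and hence everywhere. So the map $r\colon H^{i+1}(X',\OO_{X'})\to H^i(Y',V')$ commutes with $F$. If $\iota(\eta)=F(\zeta)$, then $\eta=r(\iota(\eta))=F(r(\zeta))$. This proves 2.
\end{proof}

We have no control over the alteration in Proposition \ref{prop:retraction}. The following special case of results of Bhatt \cite{Bha} makes this harmless. We include the short proof.

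\begin{lemma}\label{lem:splinter}
Let $Y$ be a projective space or a flag variety over $k$, and let $f\colon Y'\to Y$ be an alteration. Then $H^i(Y,\ca E)\to H^i(Y',f^*\ca E)$ is injective for every vector bundle $\ca E$ on $Y$ and every $i$.
\end{lemma}

\begin{proof}
It suffices to split $\OO_Y\to Rf_*\OO_{Y'}$. This map splits over a dense affine open subset. Clearing denominators, we find an effective divisor $D$ and a morphism $Rf_*\OO_{Y'}\to\OO_Y(D)$ that extends the inclusion $\OO_Y\subset\OO_Y(D)$. The variety $Y$ is globally $F$-regular \cite{LRT}, which means that $\OO_Y\to F^e_*\OO_Y(D)$ has a retraction for some $e$. The composition
\[
Rf_*\OO_{Y'}\to F^e_*Rf_*\OO_{Y'}\to F^e_*\OO_Y(D)\to\OO_Y
\]
is the desired splitting.
\end{proof}

\section{Infinitesimal quotients of supersingular abelian varieties}\label{sec:families}

We now construct families that violate the conclusions of Proposition \ref{prop:retraction}. Fix a supersingular elliptic curve $E_0$ over $k$. If $p=2$, we take the curve $y^2+y=x^3$.

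\subsection{The cohomology of the families}

Let $D$ be an abelian variety over $k$, and let $U\subset\Lie D=H^1(\wh D,\OO)$ be a subspace on which $F$ vanishes. Let $Y$ be a variety and $\ca W\subset U\otimes\OO_Y$ a subbundle. It is the Lie algebra of a finite flat subgroup scheme $\alpha_{\ca W}\subset D\times Y$ of height one, locally isomorphic to a power of $\alpha_p$. Put
\[
\ca A=(D\times Y)/\alpha_{\ca W},\qquad X=\wh{\ca A}.
\]
Let $\pi\colon X\to Y$ be the structure map and $\psi\colon X\to\wh D\times Y$ the dual of the quotient map. Note that $V=R^1\pi_*\OO_X$ equals $\Lie\ca A$, and that corresponding fibres of $\ca A$ and $X$ have the same Jacobian exponent.

\begin{lemma}\label{lem:torsor}
\begin{enumerate}
\item There is an exact sequence, functorial in the pair $(D,\ca W)$,
\[
0\to\ca W\to\Lie D\otimes\OO_Y\to V\xrightarrow{\ \sigma\ }F^*\ca W\to0,
\]
and $\sigma\circ F=0$.
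\item The sheaf $\psi_*\OO_X$ has an increasing filtration, starting with $\OO_{\wh D\times Y}$, whose graded pieces are the pullbacks of the graded pieces of the algebra $\Sym^\bullet\ca W/(w^p:w\in\ca W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $g=\dim D$ and let $r$ be the rank of $\ca W$. On each fibre, the kernel of $\Lie D\otimes\OO_Y\to V$ is $\ca W$, so its image has rank $g-r$. The relative Frobenius of $D\times Y$ over $Y$ factors through an isogeny $v\colon\ca A\to(D\times Y)^{(p)}$. Set $\sigma=\Lie v$. Frobenius has zero differential, so $\sigma$ kills the image of $\Lie D\otimes \OO_Y$. The composition of $v$ with $(D\times Y)^{(p)}\to\ca A^{(p)}$ is the Frobenius of $\ca A$, so $\sigma$ takes values in $F^*\ca W$. The kernel of $v$ has height one and order $p^{g-r}$. Hence the kernel of $\sigma$ has dimension $g-r$ on each fibre. The sequence is therefore exact on all fibres, and so it is exact. Finally, $\sigma$ commutes with the $p$-operations, and the $p$-operation on $F^*\ca W$ is zero.

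2. The map $\psi$ is a torsor under the Cartier dual of $\alpha_{\ca W}$. The coordinate ring of this dual is the restricted enveloping algebra $\Sym^\bullet\ca W/(w^p)$, in which the sections of $\ca W$ are primitive. Translation therefore preserves the filtration by degree and acts trivially on its graded pieces. Twisting by the torsor gives the result.
\end{proof}

\subsection{Failure of injectivity}

\begin{proposition}\label{prop:p+1}
Let $D=E_0^{p+1}$, let $Y=\PP^p$ be the space of lines in $U=\Lie D$, and let $\ca W=\OO(-1)$. Then $p$ divides the Jacobian exponent of the generic fibre of $\ca A$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:torsor}, the sheaf $\psi_*\pi^*\OO(-1)$ has graded pieces $\OO(-1),\dots,\OO(-p)$, pulled back from $\PP^p$. These are acyclic, so $H^{p+1}(X,\pi^*\OO(-1))=0$. On the other hand, $V(-1)$ surjects onto $\OO(-p-1)$. As $\dim Y=p$, it follows that there is a non-zero class $\eta\in H^p(Y,V(-1))$. We have $\iota(\eta)=0$, whereas $\eta$ remains non-zero on every alteration of $Y$ by Lemma \ref{lem:splinter}. We conclude by Proposition \ref{prop:retraction}.1.
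\end{proof}

For the next example let $p=2$, and write $\mathsf f$ for the Frobenius endomorphism of $E_0$ over $\FF_2$, so that $\mathsf f^2=-2$. The hermitian matrix $\left(\begin{smallmatrix}2&\mathsf f\\-\mathsf f&2\end{smallmatrix}\right)$ is positive definite of determinant $2$. It defines a polarization of $E_0^2$ whose kernel has order $4$ and contains the Frobenius kernel. Taking the product of two copies, we obtain an ample line bundle $L$ on $D=E_0^4$ with $\ker\phi_L=\alpha_U$, where $U=\Lie D$.

The differential of the commutator pairing $e^L$ is a non-degenerate form on $U$. It is alternating, being the Lie bracket of the theta group. Let $W$ be a Lagrangian plane for this form, over an algebraically closed extension of $k$. The homomorphism from $\alpha_W$ to its Cartier dual given by $e^L$ has zero differential, hence is zero. So $L$ descends to a principal polarization on $D/\alpha_W$, see \cite[\S23, Theorem 2]{Mum}.

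\begin{proposition}\label{prop:lagrangian}
Let $W$ be the generic point of the three-dimensional Lagrangian Grassmannian of $U$. Then the Jacobian exponent of $E_0^4/\alpha_W$ is even.
\end{proposition}

\begin{proof}
We may work over the variety $Y$ of isotropic flags $\ca H\subset\ca W\subset U\otimes\OO_Y$ of ranks one and two. The projection $q\colon Y\to\PP^3$ is the bundle of lines in the rank two bundle $\ca N=\OO(-1)^\perp/\OO(-1)$, which has trivial determinant. We have $\ca H=q^*\OO(-1)$, and the tautological line bundle of $q$ is $\ca M=\ca W/\ca H$. Hence
\[
Rq_*\ca M=0,\qquad Rq_*\ca M^2=\OO[-1],\qquad Rq_*\ca M^3=\ca N[-1].
\]
So $\ca H^a\ca M$ is acyclic for all $a$, and $\ca H^a\ca M^2$ is acyclic for $a=1,2$.

Put $\ca L=\ca H\ca M$. By Lemma \ref{lem:torsor}.2, the sheaf $\psi_*\pi^*\ca L$ is a successive extension of the pullbacks of $\ca H\ca M$, $\ca H^2\ca M$, $\ca H\ca M^2$ and $\ca H^2\ca M^2$. Therefore $H^3(X,\pi^*\ca L)=0$. The bundles $\ca L$ and $\ca W\otimes\ca L$ are acyclic, and $F^*\ca W\otimes\ca L$ has graded pieces $\ca H^3\ca M$ and $\ca H\ca M^3$. By Lemma \ref{lem:torsor}.1,
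\[
H^2(Y,V\otimes\ca L)=H^2(Y,F^*\ca W\otimes\ca L)=H^2(Y,\ca H\ca M^3)=H^1(\PP^3,\ca N(-1)).
\]
The last group is one-dimensional, by the exact sequence $0\to\OO(-2)\to\Omega^1_{\PP^3}\to\ca N(-1)\to0$. As before, we conclude by Lemma \ref{lem:splinter} and Proposition \ref{prop:retraction}.1.
\end{proof}

\subsection{Failure of compatibility with Frobenius}

Using Frobenius lowers the dimension of the base by one. In characteristic $2$ this brings us down to curves.

Choose $c\in k\setminus\FF_{p^2}$, and let $S$ be the quotient of $E_0^2$ by the copy of $\alpha_p$ with tangent direction $(1:c)$. By Oort \cite{Oort}, the condition on $c$ means that $S$ is not superspecial, that is, $F$ is non-zero on $\Lie S$. By Lemma \ref{lem:torsor}.1 over a point, $F(\Lie S)$ is contained in the image of $\Lie(E_0^2)$, which is a line. It follows that
\begin{equation}\label{eq:S}
F(\Lie S)=\operatorname{Im}\big(\Lie E_0\to\Lie S\big),
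\end{equation}
where $E_0\to S$ is induced by the inclusion of the first factor. The line \eqref{eq:S} is killed by $F$.

\begin{proposition}\label{prop:2p}
Let $D=S^p$, and let $U\subset\Lie D$ be the sum of the $p$ lines \eqref{eq:S}. Let $Y=\PP^{p-1}$ be the space of lines in $U$, and let $\ca W=\OO(-1)$. Then $p$ divides the Jacobian exponent of the generic fibre of $\ca A$.
\end{proposition}

\begin{proof}
The homomorphism $D_0=E_0^p\to D$ identifies $\Lie D_0$ with $U$. Let $X_0$, $V_0$, $\sigma_0$ and $\psi_0$ be the objects attached to $(D_0,\ca W)$. We have a homomorphism $X\to X_0$ lying over $\wh D\to\wh D_0$.

As $\dim Y=p-1$, there is a class $\eta_0\in H^{p-1}(Y,V_0)$ such that $\sigma_0(\eta_0)$ generates $H^{p-1}(Y,\OO(-p))=k$. Let $\eta\in H^{p-1}(Y,V)$ be its image. By functoriality, $\sigma(\eta)=\sigma_0(\eta_0)\neq0$.

The bundles $\OO(-1),\dots,\OO(-p+1)$ are acyclic on $\PP^{p-1}$. By Lemma \ref{lem:torsor}.2, the map $\psi_0^*\colon H^p(\wh D_0,\OO)\to H^p(X_0,\OO)$ is therefore an isomorphism. Its source is spanned by $u_1\cup\dots\cup u_p$, where $u_1,\dots,u_p$ is a basis of $U$. Pulling back $\iota(\eta_0)$ to $X$, we get
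\[
\iota(\eta)=\lambda\cdot\psi^*(u_1\cup\dots\cup u_p)\quad\text{for some }\lambda\in k.
\]
By \eqref{eq:S}, we can write $u_i=F(a_i)$ with $a_i\in H^1(\wh D,\OO)$. Thus
\[
\iota(\eta)=F\big(\lambda^{1/p}\cdot\psi^*(a_1\cup\dots\cup a_p)\big).
\]
Suppose that the Jacobian exponent is prime to $p$. By Proposition \ref{prop:retraction}.2, the pullback of $\eta$ to some alteration $Y'$ lies in the image of $F$. Since $\sigma\circ F=0$, the class $\sigma(\eta)$ vanishes on $Y'$. This contradicts Lemma \ref{lem:splinter}.
\end{proof}

For Theorem \ref{th:main} we need a variant over plane curves.

\begin{proposition}\label{prop:conic}
Let $p=2$ and $D=S\times S\times E_0$. Let $u_1,u_2$ span the lines \eqref{eq:S} in the first two factors, let $u_3$ span $\Lie E_0$, and put $U=\langle u_1,u_2,u_3\rangle$. On $Y=\PP^2$, with coordinates $t_1,t_2,t_3$, let $\ca W$ be the kernel of
\[
U\otimes\OO\to\OO(1),\qquad u_i\mapsto t_i.
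\]
Let $C\subset\PP^2$ be an integral curve such that the generic fibre of $\ca A|_C$ has odd Jacobian exponent. Then $C$ is contained in a conic of the form $t_1t_2=b_1t_1^2+b_2t_2^2+b_3t_3^2$ with $b_i\in k$.
\end{proposition}

\begin{proof}
Consider the exact sequence
\begin{equation}\label{eq:euler}
0\to F^*\ca W\to\OO^3\xrightarrow{(t_1^2,\,t_2^2,\,t_3^2)}\OO(2)\to0,
\end{equation}
and write $\partial$ for the boundary maps of this sequence and of its twists.

\medskip\noindent
\textbf{Step one}: \emph{there is $\eta\in H^1(\PP^2,V)$ with $\iota(\eta)=\psi^*(u_1\cup u_2)$ and $\sigma(\eta)=\lambda\,\partial(t_1t_2)$, where $\lambda\in k^\times$.}

The kernel of $\sigma$ is $(\Lie D\otimes\OO)/\ca W\cong\OO(1)\oplus\OO^2$. The inclusion of $(U\otimes\OO)/\ca W=\OO(1)$ in $V$ is a section $e\in H^0(V(-1))$, and the image of $u_i$ in $H^0(V)$ is $t_ie$. Hence $\psi^*u_i=t_i\,\iota(e)$. The square $\iota(e)^2\in H^2(X,\pi^*\OO(-2))$ maps to $e\wedge e=0$ in $H^0(R^2\pi_*\OO_X(-2))$. Moreover, $H^2(\PP^2,\OO(-2))=0$. By the Leray spectral sequence, $\iota(e)^2=\iota(\epsilon)$ for some $\epsilon\in H^1(V(-2))$. Put $\eta=t_1t_2\,\epsilon$. Then
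\[
\iota(\eta)=t_1t_2\,\iota(e)^2=\psi^*(u_1\cup u_2).
\]

The graded pieces of $\psi_*\OO_X$ are the pullbacks of $\OO$, $\ca W=\Omega^1_{\PP^2}(1)$ and $\bigwedge^2\ca W=\OO(-1)$. The last two are acyclic, so $\psi^*\colon H^2(\wh D,\OO)\to H^2(X,\OO)$ is an isomorphism. In particular $\iota(\eta)\neq0$, so $\epsilon\neq0$. Since $(\ker\sigma)(-2)$ is acyclic, $\sigma(\epsilon)\in H^1(F^*\ca W(-2))$ is non-zero. By \eqref{eq:euler}, this group is spanned by $\partial(1)$. So $\sigma(\epsilon)=\lambda\,\partial(1)$ with $\lambda\neq0$, and $\sigma(\eta)=\lambda\,\partial(t_1t_2)$.

\medskip\noindent
\textbf{Step two}: \emph{restriction to $C$.}

By \eqref{eq:S}, both $u_1$ and $u_2$ lie in the image of $F$, and hence so does $\iota(\eta)$. Apply Proposition \ref{prop:retraction}.2 to $X|_C$. We obtain an alteration $C'\to C$ on which $\eta$ lies in the image of $F$. Therefore $\sigma(\eta)$, and with it $\partial(t_1t_2)$, vanishes on $C'$. By the pullback of \eqref{eq:euler} to $C'$, the section $t_1t_2$ then lies in the image of $H^0(C',\OO^3)=k^3$. This is the assertion.
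\end{proof}

\section{The integral Hodge conjecture for one-cycles}

In this section we return to characteristic zero. We prove Theorem \ref{th:main} by computing a reduction modulo $2$, and Theorem \ref{th:allprimes} by lifting.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemmas \ref{lem:cycles} and \ref{lem:ppav}, it suffices to show that $n(A)$ is even.

\medskip\noindent
\textbf{Step one}: \emph{the points of order two.}

Put $\varpi=2^{1/3}$ and consider the curves
\[
E_s\colon\quad y^2+\varpi^2s\,xy+y=x^3 .
\]
The discriminant is $4s^3-27$, and the $j$-invariant is $4s^3(4s^3-24)^3/(4s^3-27)$. For $s=1$ this equals $32000/23$, in agreement with the notation $E_1$. Choose $s\in\CC$ with $E\cong E_s$. Then $s$ is transcendental.

In the coordinates $T=x/y$ and $Z=1/y$ at the origin, the equation reads
\[
Z(1+\varpi^2sT+Z)=T^3.
\]
The points of order two are those with $2+\varpi^2sT+Z=0$. For these points $Z=-T^3$, and so they are given by
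\begin{equation}\label{eq:twotorsion}
T=\varpi w,\qquad Z=-2w^3,\qquad w^3=sw+1 .
\end{equation}
The same formulas with $s=1$ describe $E_1[2]$.

Let $K\subset\CC$ be a finite extension of $\QQ(s)$ that contains $\varpi$ and the roots of both cubics. Extend the $2$-adic Gauss valuation of $\QQ(s)$ to $K$, and let $R$ be the resulting discrete valuation ring. The residue class of $s$ is transcendental over $\FF_2$. Both $E$ and $E_1$ have good reduction over $R$, with special fibre $E_0\colon y^2+y=x^3$.

Let $c_1,c_2,w_1,w_2$ be the residue classes of the values of $w$ at $P_1,Q_1,P,Q$ respectively. Then $c_1,c_2$ are distinct roots of $w^3+w+1$. Hence $c=c_2/c_1$ lies in $\FF_8\setminus\FF_2$, and so $c\notin\FF_4$. The roots of the cubic in \eqref{eq:twotorsion} have sum $0$ and product $1$, so
\[
w_1w_2(w_1+w_2)=1.
\]
Moreover, $w_1$ is transcendental over $\FF_2$, because the residue class of $s$ is. Therefore $(w_1:w_2:1)$ lies over the generic point of the smooth cubic
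\[
C\colon\quad t_1t_2(t_1+t_2)=t_3^3 .
\]

\medskip\noindent
\textbf{Step two}: \emph{the reduction of $A$.}

Let $G\subset E_1^4\times E$ be the group of order $16$ in the statement. Its closure $\ca G$ in the abelian scheme over $R$ is a finite flat subgroup scheme. Thus $A$ has good reduction $A_0=E_0^5/\ca G_0$, where $\ca G_0$ is the special fibre of $\ca G$.

By \eqref{eq:twotorsion}, each of the four generators of $G$ has $T$-coordinates $\varpi v$, where $v\in R^5$ has non-zero reduction. The closure of the subgroup that it generates is $\Spec R[\varepsilon]/(\varepsilon^2-\varpi\varepsilon)$, embedded by $T=\varepsilon v$. So $\Lie\ca G_0$ contains the reduction of $v$. In this way we find the vectors
\[
(c_1,c_2,0,0,0),\quad(0,0,c_1,c_2,0),\quad(c_1,0,0,0,w_1),\quad(0,0,c_1,0,w_2)
\]
in $\Lie\ca G_0$. They are linearly independent, so the Frobenius kernel of $\ca G_0$ has order at least $16$. It follows that $\ca G_0$ is the subgroup scheme of height one whose Lie algebra they span.

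The quotient of $E_0^5$ by the subgroup scheme corresponding to the first two vectors is $D=S\times S\times E_0$, with $S$ defined by the direction $(1:c)$. Let $u_1,u_2,u_3\in\Lie D$ be the images of $(c_1,0,0,0,0)$, $(0,0,c_1,0,0)$ and $(0,0,0,0,1)$. Then $A_0=D/\alpha_W$, where $W$ is spanned by $u_1+w_1u_3$ and $u_2+w_2u_3$. As the characteristic is $2$, this is the fibre over $(w_1:w_2:1)$ of the family in Proposition \ref{prop:conic}.

The cubic $C$ is not contained in a conic. By Proposition \ref{prop:conic}, $n(A_0)$ is even. By Lemma \ref{lem:spec}, so is $n(A)$.
\end{proof}

\subsection{Counterexamples at every prime}

\begin{proof}[Proof of Theorem \ref{th:allprimes}]
Propositions \ref{prop:2p} and \ref{prop:p+1} provide an abelian variety $A_0$ of dimension $g$ over the function field of $\PP^d_{\overline\FF_p}$ such that $p$ divides $n(A_0)$. Choose any polarization on $A_0$, and apply Lemmas \ref{lem:lift} and \ref{lem:cycles}.
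\end{proof}

\section{The integral Tate conjecture for one-cycles}

\begin{proof}[Proof of Theorem \ref{th:tate}]
Embed the function field of $\PP^d_{\overline\FF_p}$ in $k$. Let $A$ be the base change to $k$ of the generic fibre in Proposition \ref{prop:2p} or \ref{prop:p+1}, according to the value of $(g,d)$. Then $A$ is supersingular and $p$ divides $n(A)$. This proves 1.

The crystalline class of an element of $\CH_1\otimes\ZZ_p$ determines its intersection numbers with divisors. If $\rho_A$ were $p$-adically algebraic, Lemma \ref{lem:cycles} would give $1\in n(A)\ZZ_p$, which is false. This proves 2. Assertion 3 follows in the same way, using Lemma \ref{lem:ppav}.

For $p=2$, the surface $S$ is defined over $\FF_8$ if we choose $c\in\FF_8\setminus\FF_2$. The fourfold of Proposition \ref{prop:2p} is then the quotient of $S\times S$ by the copy of $\alpha_2$ with direction $(1:t)$, which is defined over $\FF_8(t)$.
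\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fourfold}]
The fourfold in Proposition \ref{prop:lagrangian} is supersingular and principally polarized. It is defined over a field of transcendence degree three over $\FF_2$, and its Jacobian exponent is even. Lemma \ref{lem:cycles} gives the first assertion. Lemmas \ref{lem:lift} and \ref{lem:cycles} give the second.
\end{proof}

Since the examples are supersingular, they govern the generic behaviour of all other Newton strata.

\begin{corollary}\label{cor:newton}
Let $g\geq2p+2$, or let $p=2$ and $g\geq4$. Consider the moduli space of principally polarized abelian varieties of dimension $g$ over $\overline\FF_p$. At the geometric generic point of every non-supersingular Newton stratum, including the ordinary one, the minimal class is not $p$-adically algebraic.
\end{corollary}

\begin{proof}
Proposition \ref{prop:p+1} together with Lemma \ref{lem:ppav}, or Proposition \ref{prop:lagrangian}, gives a supersingular principally polarized abelian variety of dimension at most $g$ whose Jacobian exponent is divisible by $p$. Multiplying by a power of $E_0$, we may assume that its dimension is $g$. Every non-supersingular closed Newton stratum contains the supersingular locus, and it is irreducible by \cite[Theorem A]{CO}. Its generic point therefore specializes to our example, and Lemmas \ref{lem:spec} and \ref{lem:cycles} apply.
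\end{proof}

\begin{remark}\label{rem:EGFS}
For $g\geq4$, the generic principally polarized abelian variety of dimension $g$ over $\QQ$ also specializes to the product of the fourfold of Proposition \ref{prop:lagrangian} with $E_0^{g-4}$. Hence every curve on a very general principally polarized complex abelian variety of dimension $g\geq 4$ has as its class an even multiple of the minimal class. This recovers the case of curves in \cite[Theorem 1.1]{EGFS}.
\end{remark}

\begin{remark}
Let $A$ be as in Theorem \ref{th:main}. Lemma \ref{lem:cycles} with $\Lambda=\ZZ_2$ shows that the class $\rho_A$ in $2$-adic \'etale cohomology does not come from $\CH_1(A\times\wh A)\otimes\ZZ_2$. So the integral Tate conjecture for one-cycles, in the $\ell$-adic form considered in \cite{BGF}, fails for an abelian variety over the algebraic closure of $\QQ(s)$.
\end{remark}

Our obstruction needs the reduction modulo $p$ to move in a family of positive dimension. It therefore says nothing about the one remaining algebraically closed subfield of $\CC$.

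\begin{question}\label{q:numberfields}
Does the integral Hodge conjecture for one-cycles hold for every complex abelian variety that is defined over $\overline\QQ$?
\end{question}

\end{document}
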